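# Deletion codes from unordered packings: optimal list decoding, and two deletions with redundancy (5/2) log n

Claude

*Autonomous unpublished manuscript*

**Abstract.** For fixed $t$, we show that codes list-decodable from $t$ deletions with list size $t!$ exist with redundancy $t\log n+O(\log\log n)$. This matches the sphere-packing bound to first order. In particular, it determines the optimal leading coefficient for two deletions and every fixed list size $L\ge2$. For unique decoding, we lower the best known coefficient from $3$ to $5/2$ for two deletions and from $5$ to $4$ for three. We also show that the coefficient $2t-1$ is not optimal for any $t\ge2$.

## 1. Introduction

Fix an alphabet $\Sigma$ of size $q\ge2$ and an integer $t\ge2$. A set $C\subseteq\Sigma^n$ is a *$(t,L)$-code* if every word of length $n-t$ is a subsequence of at most $L$ words of $C$. Thus a $(t,1)$-code corrects $t$ deletions. Let $r(n,t,L)$ be the least redundancy $\log(q^n/|C|)$ of a $(t,L)$-code.

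Logarithms are binary and $n$ is large. Implied constants may depend on $q,t,L$, and "polylog" means at most $(\log n)^{O(1)}$.

### Previous results

Levenshtein [10] proved $t\log n-O(1)\le r(n,t,1)\le 2t\log n+O(1)$. For binary codes, Alon, Bourla, Graham, He and Kravitz [1] improved the upper bound by $\log\log n$. Explicit codes now attain the coefficient $2t$; see [5] and its references. The best known upper bound is due to En Gad [4]:
$$r(n,t,1)\le(2t-1)\log n+O(\log\log n).$$
He left open whether the coefficient $2t-1$ is optimal.

For binary list decoding, Guruswami and Håstad [7] obtained the coefficient $3$ for $t=L=2$. Lin [12] proved
$$r(n,t,L)\le (t+t/L)\log n-\tfrac1L\log\log n+O(1),$$
and matched the sphere-packing bound for lists of size $\Omega(\log n)$. These bounds do not reach the coefficient $t$ for any fixed list size.

### New results

**Theorem 1.** For every fixed $L\ge t!$,
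$$t\log n-O(1)\le r(n,t,L)\le t\log n+O(\log\log n).$$
In particular, $r(n,2,2)=2\log n+O(\log\log n)$.

The lower bound is classical; the upper bound is new.

**Theorem 2.**

- (a) $r(n,2,1)\le \frac52\log n+O(\sqrt{\log n\log\log n})$.
- (b) $r(n,3,1)\le 4\log n+O(\sqrt{\log n\log\log n})$.
- (c) For $t\ge4$, $r(n,t,1)\le\left(2t-1-\frac1{t!}\right)\log n+O(\log\log n)$.

Theorem 2 answers En Gad's question for deletion codes: $2t-1$ is never optimal. We do not determine the optimal coefficient for unique decoding. Our codes are not explicit, and unlike [4] we do not treat substitutions.

### The idea

Kim, Lee and Oh [9], building on Levenshtein [11], construct optimal single-deletion codes of length four in two stages. A Steiner or group divisible system determines the *unordered set* of letters of a codeword. A small local code then determines their *order*.

Our construction has a similar separation for long words on a fixed alphabet, with short blocks playing the role of letters. One packing of multisets determines which blocks were damaged. A second, much cheaper packing determines the unordered multiset of their states. Only the order remains, which gives a list of size $t!$. Resolving the order gives Theorem 2.

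The main new tool is a way to cut words into blocks so that every deletion shortens exactly one block and changes no blocks other than it and its neighbours.

## 2. Cutting words into blocks

Write $[n]=\{1,\dots,n\}$, and let $\mathbf e_h$ denote a unit vector. The *triple* at $h$ is $\{h-1,h,h+1\}$. We say that $x$ *contains* $y$ if $y$ is a subsequence of $x$.

A *block system* with parameters $R,B$ consists of a set $X\subseteq\Sigma^n$, a function $\lambda:[R]\to\{0,\dots,B\}$, and a *state vector* $s(z)\in[R]^n$ for every word $z$ that lies in $X$ or is a length-$(n-t)$ subsequence of a word of $X$. Put $b_j(z)=\lambda(s_j(z))$. Whenever $x\in X$ contains $y\in\Sigma^{n-t}$, there must be a multiset $H(x,y)$ of $t$ elements of $[n]$, and the following must hold.

- **(B1)** $b(x)-b(y)=\sum_{h\in H(x,y)}\mathbf e_h$.
- **(B2)** $s_j(x)=s_j(y)$ unless $j$ lies in the triple at some $h\in H(x,y)$.
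- **(B3)** Distinct words of $X$ containing the same $y$ have distinct state vectors.
- **(B4)** Each state has an associated residue modulo 10, and the residue of $s_j(z)$ is $j \bmod 10$.

**Proposition 3.** There are polylog parameters $R,B$ with the following property. If every block system with these parameters can be partitioned into at most $Q$ sets that are $(t,L)$-codes, then $r(n,t,L)\le\log Q+O(\log\log n)$.

The rest of this section proves the proposition. Put
$$k=\lceil\log^2n\rceil,\quad W=2k^2,\quad A=6kW,\quad U=4AW^2,\quad S=2kU.$$
A *descendant* of $x\in\Sigma^n$ is a subsequence of length at least $n-t$, including $x$ itself.

### 2.1 A noisy reference word

Let $\nu$ be the probability distribution on all finite words with $\nu(w)$ proportional to $(2q)^{-|w|}(|w|+1)^{-2}$. Given $x$, treat its letters independently. Keep each letter with probability $1-1/W$, and otherwise replace it by a word drawn from $\nu$. Let $\kappa_x(\theta)>0$ be the probability that the result is $\theta$.

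**Lemma 4.** There is a polylog $\Lambda\ge1$ such that $\kappa_x\le\Lambda\kappa_{x'}$ pointwise whenever $x,x'\in\Sigma^n$ contain a common word of length $n-t$.

*Proof.* Let $*$ denote convolution under concatenation, and let $\mu_a$ be the output distribution of the letter $a$. Since
$$\sum_{i=0}^{\ell}(i+1)^{-2}(\ell-i+1)^{-2}=O((\ell+1)^{-2}),$$
there is a constant $C$ with $\nu*\nu\le C\nu$ and $\nu/W\le\mu_a\le C\nu$. Hence both $\mu_a*\mu_b$ and $\mu_b*\mu_a$ lie between $\nu(\varnothing)\mu_b/W$ and $C^3W\mu_b$.

Apply this to a deleted letter $a$ and a neighbouring letter $b$. One deletion changes every output probability by a factor of at most $O(W)$ in either direction. So $\Lambda=O(W^{2t})$ suffices. ∎

### 2.2 Locating windows

Fix $\theta$. A *window* is a substring of length $W$. Its *label* is the least position of $\theta$ at which one of its length-$k$ substrings starts, or $0$ if there is none. The label depends only on $\theta$ and the content of the window.

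A word $y$ has $N=|y|-W+1$ windows, with labels $J_1,\dots,J_N\in[0,|\theta|]$. Call $y$ *regular* if

- **(R1)** $J_1\le A$ and $J_N\ge|\theta|-A$;
- **(R2)** $|J_{i+1}-J_i|\le A$ for all $i$;
- **(R3)** $J_{i'}-J_i\ge(i'-i)/2-A$ for all $i\le i'$.

**Lemma 5.** If $x$ is uniform in $\Sigma^n$ and $\theta$ is drawn from $\kappa_x$, then with probability $1-o(1)$ every descendant of $x$ is regular.

*Proof.* Consider the following three events.

1. Every replacement word has length at most $k$.
2. Among any $W+t$ consecutive letters of $x$, at most $k$ are replaced.
3. For every interval $I$ of at most $k+t$ positions, no length-$k$ subsequence of $x_I$ is a substring of the output of the letters before $I$, or of the output of the letters after $I$.

The first two fail with probabilities $O(n2^{-k})$ and $O(n2^k/k!)$. In the third, each fixed subsequence is uniform and independent of the two outputs, which have expected length $O(n)$. So the third event fails with probability $n^2k^{O(1)}q^{-k}$. Assume that all three hold.

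Let $g(a)$ be one plus the length of the output of $x_1\cdots x_{a-1}$. Its increments lie in $[0,k]$. For $a\le a'$, event 2 gives
$$g(a')-g(a)\ge(W-k)\lfloor(a'-a)/W\rfloor\ge(a'-a)/2-W.$$

Suppose window $i$ of a descendant starts at the letter $x_{a_i}$. At least $W-k$ of its letters are unreplaced, and they form at most $k+t+1$ intervals of $x$. One of these has length at least $k$, so some length-$k$ substring of the window occurs in $\theta$. By event 3, every such occurrence starts between $g(a_i)-k$ and $g(a_i)+k(W+t)$. Thus
$$|J_i-g(a_i)|\le2kW.$$
Conditions (R1)–(R3) follow, since $a_1\le t+1$, $a_N\ge n-W-t+1$, and $1\le a_{i+1}-a_i\le t+1$. ∎

### 2.3 The cuts

Put $m=\lfloor|\theta|/S\rfloor$. If some descendant is regular, then (R1)–(R3) give $2\le m\le n$. Let $\sigma(u)=1/(1+e^u)$. For a regular descendant $y$ and an offset $\xi\in[0,1)$, define
$$F_j(y)=\sum_{i=1}^N\sigma\!\left(\frac{J_i-jS}{U}\right),\qquad \ell_j(y)=\lfloor F_j(y)+\xi\rfloor\qquad(1\le j<m).$$
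Set $\ell_0(y)=0$ and $\ell_m(y)=|y|$. These *cuts* are nondecreasing in $j$. *Block $j$* of $y$ consists of the letters in positions $\ell_{j-1}+1,\dots,\ell_j$.

Since $ne^{1-k}<1$, for $1\le j<m$ we have
$$\#\{i:J_i\le jS-(k-1)U\}-1\ \le\ \ell_j(y)\ \le\ \#\{i:J_i<jS+(k-1)U\}+1.\tag{1}$$
So block $j$ has length at most $\#\{i:(j-2)S<J_i<(j+1)S\}+W+2$, including when $j=1$ or $j=m$. By (R3), this is at most $B:=7S$.

Let $X_\theta$ be the set of $x\in\Sigma^n$ such that every descendant $y$ is regular and every $F_j(y)+\xi$ is at distance more than $2e^{-k}$ from the integers. For uniform $\xi$, the second condition fails with probability $O(n^{t+1}e^{-k})=o(1)$. By Lemma 5, we can therefore fix $\xi$ so that
$$\sum_\theta\sum_{x\in X_\theta}\kappa_x(\theta)\ge q^n/2.\tag{2}$$

**Lemma 6.** Let $y,y'$ be descendants of a word of $X_\theta$, where $y'$ arises from $y$ by one insertion. There is an index $h$ such that:

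- block $h$ becomes one letter longer, and all other blocks keep their lengths;
- all blocks outside the triple at $h$ are unchanged;
- every block changes by at most three insertions and deletions.

*Proof.* Let $p$ be the position of the new letter. The insertion replaces $r\le W-1$ consecutive windows by $r+1$ windows and preserves the contents of all others. Choose a preserved window adjacent to the replaced ones. Its index in $y$ is $i^*=p-W$ if $p>W$, and $i^*=p$ otherwise. Let $J^*$ be its label. By (R2), all removed and added windows have labels within $AW$ of $J^*$.

Both $\sigma$ and $1-\sigma$ have logarithmic derivative of absolute value at most $1$. Put $\eta=AW/U=1/(4W)$. Since $r<W$,
$$(r+1)e^{-\eta}-re^{\eta}>0,\qquad (r+1)e^{\eta}-re^{-\eta}<2.$$
For $1\le j<m$, write $\Delta_j=F_j(y')-F_j(y)$ and $u_j=(J^*-jS)/U$. Applying these estimates to $\sigma$ and to $1-\sigma$ gives
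$$0<\Delta_j<2\sigma(u_j),\qquad 0<1-\Delta_j<2(1-\sigma(u_j)).\tag{3}$$
In particular, every cut increases by $0$ or $1$.

Call cut $j$ *left* if $j=0$ or $u_j\ge k$, and *right* if $j=m$ or $u_j\le-k$. The left cuts form an initial segment and the right cuts a final segment. As $S=2kU$, at most one cut is neither.

Suppose $j\ge1$ is left. Then $\Delta_j<2e^{-k}$, so $\ell_j$ is unchanged by the definition of $X_\theta$. Also $J^*\ge S$, so $i^*>3W$ by (R1) and (R2). By (R2) and (R3), every window of $y$ with $i\ge i^*-3W$ has label at least $J^*-3AW\ge jS+(k-1)U$. Thus (1) gives $\ell_j(y)\le i^*-3W<p$.

Suppose $j<m$ is right. Then $1-\Delta_j<2e^{-k}$, so $\ell_j$ increases by one. Also $J^*\le|\theta|-S$, so $N-i^*>3W$. Every window of $y$ with $i\le i^*+3W$ has label at most $J^*+3AW\le jS-(k-1)U$. Thus (1) gives $\ell_j(y)\ge i^*+3W-1\ge p$.

The cuts that increase are therefore exactly those with $j\ge h$, for some $h\in[m]$. This proves the first assertion.

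Cuts $j\le h-2$ are left and cuts $j\ge h+1$ are right. A block between two left cuts or two right cuts is unchanged. This proves the second assertion.

Finally, each end of a block moves past at most one letter of $y$, and the block may gain the new letter. This proves the third. ∎

Colour the words of length at most $B$ so that distinct words within $6t$ insertions and deletions receive different colours. Greedy colouring uses polylog many colours. (Similar local sketches appear in [7].) Regard blocks $m+1,\dots,n$ as empty, and define
$$s_j(z)=(\text{length of block }j,\ \text{colour of block }j,\ j\bmod10).$$
Let $\lambda$ read off the length.

Applying Lemma 6 along a chain of $t$ insertions from $y$ to $x$ gives (B1) and (B2). If $x,x'$ both contain $y$, their corresponding blocks are within $6t$ insertions and deletions, which gives (B3). Property (B4) is immediate. So every nonempty $X_\theta$ is a block system with polylog parameters.

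### 2.4 Agreeing on the reference word

We use exponential clocks, as in correlated sampling [8] and random graph decompositions [13]. Give each finite word $\theta$ an independent exponential variable $\tau_\theta$ of mean one. Say that $\theta$ *wins* $x$ if
$$\Lambda\,\frac{\tau_\theta}{\kappa_x(\theta)}<\frac{\tau_{\theta'}}{\kappa_x(\theta')}\qquad\text{for all }\theta'\ne\theta.$$
The left side is exponential with rate $\kappa_x(\theta)/\Lambda$. The infimum of the right sides is an independent exponential with rate $1-\kappa_x(\theta)$. So $\theta$ wins $x$ with probability at least $\kappa_x(\theta)/\Lambda$.

Suppose $\theta$ wins $x$ and $\theta'\neq\theta$ wins $x'$. Multiplying the two relevant inequalities gives
$$\Lambda^2<\frac{\kappa_x(\theta)}{\kappa_{x'}(\theta)}\cdot\frac{\kappa_{x'}(\theta')}{\kappa_x(\theta')}.$$
By Lemma 4, $x$ and $x'$ have no common subsequence of length $n-t$. In particular they are distinct.

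Let $Y_\theta$ be the set of words of $X_\theta$ won by $\theta$. By (2), some outcome has $\sum_\theta|Y_\theta|\ge q^n/(2\Lambda)$. By hypothesis, each $Y_\theta$ contains a $(t,L)$-code of size at least $|Y_\theta|/Q$. The union of these codes is a $(t,L)$-code of size at least $q^n/(2\Lambda Q)$. This proves Proposition 3. ∎

## 3. Optimal list decoding

From now on, fix a block system $X$ with polylog parameters. A *check of cost $Q$* is a function on $X$ taking at most $Q$ values. We partition $X$ by the values of several checks, so their costs multiply.

The following standard packing (compare [3, 6]) plays a role similar to that of the Steiner system in [9].

**Lemma 7.** For fixed $u$ and any nonempty finite set $\Omega$, there is a map $\varphi$ from $\Omega$ to an abelian group of order $O(|\Omega|^u)$ such that every multiset of $u$ elements is determined by the sum of its images.

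*Proof.* Embed $\Omega$ in a prime field of size $O(|\Omega|)$ and characteristic greater than $u$. Put $\varphi(a)=(a,a^2,\dots,a^u)$ and apply Newton's identities. ∎

Call $\sum_i\varphi(a_i)$ the *$u$-fingerprint* of a sequence $(a_i)$ over $\Omega$. If two sequences differ in at most $u$ places and have the same $u$-fingerprint, they are rearrangements of each other.

The *location check* is $\sum_jb_j(x)\varphi(j)$, with $\Omega=[n]$ and $u=t$. It costs $O(n^t)$. By (B1), its value together with $y$ determines $H(x,y)$.

**Proof of Theorem 1.** For each residue $a$ modulo $2t+1$, split $[n]$ into intervals by cutting after every $j\equiv a$. View the tuple of states on an interval as one symbol, and record the $t$-fingerprint of the resulting sequence. These $2t+1$ checks have polylog total cost. Record the location check as well.

Consider all words of $X$ that contain a given $y$ and have given check values. They share the same multiset $H$. The triple at $h$ is split only when $a\equiv h-1$ or $a\equiv h$. Hence some residue $a$ splits none of the $t$ triples.

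For that residue, (B2) shows that all our words have the same symbols outside one fixed set of at most $t$ intervals. The fingerprint determines the multiset of symbols on those intervals. There are therefore at most $t!$ possible state vectors, and by (B3) at most $t!$ words. Proposition 3 gives the upper bound.

For the lower bound we use Levenshtein's argument [10]. A word with $\rho$ runs has at least $\binom{\rho-t+1}{t}$ distinct subsequences of length $n-t$, obtained by shortening $t$ pairwise nonadjacent runs. All but an exponentially small fraction of words have at least $n/3$ runs. Double counting gives $|C|=O(q^n/n^t)$ for every $(t,L)$-code $C$. ∎

## 4. Resolving the order for two and three deletions

### 4.1 Two common checks

We need a colouring version of Behrend's construction [2].

**Lemma 8.** Let $P\ge K\ge2$ be integers. There is a colouring of $\mathbb Z_P$ with $\exp(O(\sqrt{\log P\log K}))$ colours with the following property. Suppose $a,b,c$ have the same colour and
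$$\alpha(a-b)+\beta(a-c)\equiv0\pmod P,$$
where $\alpha,\beta$ are integers with $0<|\alpha|,|\beta|\le K$ and $\alpha+\beta\ne0$. Then $a=b=c$.

*Proof.* Put $d=\lceil\sqrt{\log P/\log K}\rceil$ and $M=\lceil P^{1/d}\rceil$. Write $a\in[0,P)$ in base $M$ with digits $a_0,\dots,a_{d-1}$. Colour $a$ by $\lfloor2Ka/P\rfloor$, all the numbers $\lfloor2Ka_i/M\rfloor$, and $\sum_i a_i^2$. This uses at most $(2K)^{d+1}dM^2$ colours.

For a monochromatic solution, the left side of the congruence has absolute value less than $P$, so it is zero. The corresponding expression in each digit has absolute value less than $M$. These expressions all vanish too, by induction from the lowest digit.

If two of the three digit vectors coincide, the relation forces all three to coincide. Otherwise they are three distinct collinear points on a sphere, which is impossible. ∎

Let $\mathcal W=\{w\in\mathbb Z^R:\|w\|_1\le12\}$, a set of polylog size. By a union bound, there is $c\in\{1,\dots,|\mathcal W|\}^R$ with $\langle c,w\rangle\ne0$ for all nonzero $w\in\mathcal W$. Put $K=12|\mathcal W|$, so that $|\langle c,w\rangle|\le K$ on $\mathcal W$.

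Let $P>K$ be a prime, specified below, with $P=O(n)$. For an integer $j$, let $\psi(j)$ consist of $j\bmod10$ and the colour of $j\bmod P$ from Lemma 8. Put
$$\chi(j)=(\psi(j-2),\psi(j-1),\dots,\psi(j+2)).$$
We use two checks.

- **(C1)** The 12-fingerprint of the sequence $(\chi(j),s_j(x))_{j\in[n]}$. It costs $\exp(O(\sqrt{\log n\log\log n}))$.
- **(C2)** $\sum_j j\,c_{s_j(x)}\bmod P$. It costs $P$.

Suppose distinct $x,x'\in X$ contain a common $y\in\Sigma^{n-t}$ and agree on these checks. Write $s=s(x)$, $s'=s(x')$ and $Z=\{j:s_j\ne s'_j\}$. The set $Z$ is nonempty by (B3). In both applications below, (B2) gives $|Z|\le12$.

By (C1), there is a permutation $\pi$ of $Z$ with
$$\chi(\pi j)=\chi(j),\qquad s'_{\pi j}=s_j.$$
It has no fixed point, so each $j-\pi j$ is a nonzero multiple of 10. Define
$$v=\sum_j j\,(\mathbf e_{s_j}-\mathbf e_{s'_j})=\sum_{j\in Z}(j-\pi j)\,\mathbf e_{s_j}\in\mathbb Z^R.\tag{4}$$
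Check (C2) says that $\langle c,v\rangle\equiv0\pmod P$.

### 4.2 Three deletions

**Proof of Theorem 2(b).** Take $n+4<P\le2n+8$. Use the location check, (C1) and (C2). Their total cost is $n^4\exp(O(\sqrt{\log n\log\log n}))$. By Proposition 3, it suffices to rule out a pair $x,x'$ as above that also agrees on the location check.

For such a pair, $H(x,y)=H(x',y)$. Partition $Z$ into at most three nonempty parts $Z_i$, each contained in the triple at some $h_i\in H(x,y)$. Write $i(j)$ for the part containing $j$.

Form a graph on the parts by joining $i(j)$ to $i(\pi j)$ for all $j\in Z$. This graph has no loops and no isolated vertices. So it has two or three vertices, and some vertex, say 1, is adjacent to all the others.

Put $g_1=h_1$. For $i\ne1$, adjacency gives $\chi(h_1+o)=\chi(h_i+o')$ for some $o,o'\in\{-1,0,1\}$. Put $g_i=h_i+o'-o$. All the $g_i$ have the same $\psi$-colour. Moreover,
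$$j-\pi j=g_{i(j)}-g_{i(\pi j)}\qquad(j\in Z),\tag{5}$$
since both sides are multiples of 10 and they differ by at most 6.

Let $w_i=\sum_{j\in Z_i}(\mathbf e_{s_j}-\mathbf e_{s'_j})\in\mathcal W$. By (B4), each $w_i$ is nonzero. Also $\sum_i w_i=0$, and (4) and (5) give $v=\sum_i g_iw_i$. The nonzero integers $\gamma_i=\langle c,w_i\rangle$ therefore satisfy
$$\sum_i\gamma_i=0,\qquad\sum_i\gamma_ig_i\equiv0\pmod P.$$

It follows that all the $g_i$ are congruent modulo $P$. For two parts this holds because $P>K$ is prime, and for three parts it is Lemma 8. As the $g_i$ lie in $[-1,n+2]$, they are equal. Then (5) gives $\pi j=j$, a contradiction. ∎

### 4.3 Two deletions

Here we merge the quadratic part of the location check with a random linear check.

**Proof of Theorem 2(a).** Take $\sqrt n\le P\le2\sqrt n$. Let $\mathcal V\subset\mathbb Z\times\mathbb Z^R$ consist of the following vectors:

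1. $(z,w)$, where $|z|\le24Bn$ and $w\in\mathcal W$;
2. $(2D(E'+\epsilon),\,Dw+E'w')$, where $D,E'\in[-2n,2n]$ are multiples of $P$, $|\epsilon|\le2$, and $w,w'\in\mathcal W$.

Then $48n\le|\mathcal V|\le n(\log n)^{O(1)}$. Choose a prime $p$ with $|\mathcal V|<p\le2|\mathcal V|$. By a union bound, there is $c'\in\mathbb F_p^R$ such that
$$z+\langle c',w\rangle\not\equiv0\pmod p\quad\text{for all }(z,w)\in\mathcal V\text{ with }w\not\equiv0\pmod p.\tag{6}$$
In addition to (C1) and (C2), use

- **(C3)** $\sum_j j\,b_j(x)\bmod 2n$;
- **(C4)** $\sum_j\bigl(j^2b_j(x)+j\,c'_{s_j(x)}\bigr)\bmod p$.

The total cost is $n^{5/2}\exp(O(\sqrt{\log n\log\log n}))$.

Suppose distinct $x,x'$ contain $y$ and agree on all four checks. Write $H(x,y)=\{h_1,h_2\}$ and $H(x',y)=\{h_3,h_4\}$. By (B1) and (C3), $h_1+h_2=h_3+h_4$. Put $D=h_1-h_3$ and $E=h_1-h_4$. Then $h_1^2+h_2^2-h_3^2-h_4^2=2DE$, so (C4) gives
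$$2DE+\langle c',v\rangle\equiv0\pmod p.\tag{7}$$

**Claim.** The vector $(2DE,v)$ is nonzero modulo $p$ and is an integer multiple of a member of $\mathcal V$.

The claim contradicts (7). This is immediate if $v\equiv0\pmod p$, and otherwise it follows from (6). By Proposition 3, it remains only to prove the claim.

*Case 1: $DE=0$.* The two multisets coincide, so $Z$ is covered by the triples at $h_1$ and $h_2$. Every $j-\pi j$ equals $\pm\mu$, where $\mu$ is the unique multiple of 10 within distance 2 of $h_1-h_2$. Here $0<|\mu|<n$. Thus $v=\mu w$ with $w=\sum_{j\in Z}\pm\mathbf e_{s_j}\in\mathcal W$.

The only other element of $Z$ congruent to $j$ modulo 10 is $\pi j$, and $s_{\pi j}\ne s'_{\pi j}=s_j$. By (B4), the states $s_j$ with $j\in Z$ are therefore distinct. So $w\not\equiv0\pmod p$, and $(2DE,v)=\mu(0,w)$ is as claimed.

*Case 2: $DE\ne0$.* Now $2DE\not\equiv0\pmod p$, so we only need to exhibit $(2DE,v)$ as a multiple of a member of $\mathcal V$.

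By (C1), the sums of $b_j(x)$ and of $b_j(x')$ over each $\chi$-class agree. By (B1), after possibly exchanging $h_3$ and $h_4$,
$$\chi(h_1)=\chi(h_3),\qquad\chi(h_2)=\chi(h_4).$$
This exchange does not affect $2DE$. In particular, $D=h_1-h_3=h_4-h_2$ is a multiple of 10. For each $j\in Z$, choose $i(j)\in\{1,2,3,4\}$ with $|j-h_{i(j)}|\le1$.

Suppose first that $i(j)$ and $i(\pi j)$ have the same parity for all $j\in Z$. Then every $j-\pi j$ equals $\pm D$. So $v=Dw$ with $w\in\mathcal W$, and $(2DE,v)=D(2E,w)$, as required.

Otherwise, $\chi(h_i+o)=\chi(h_{i'}+o')$ for some odd $i$, even $i'$, and $o,o'\in\{-1,0,1\}$. Put $\epsilon=o'-o$ and
$$g_1=h_1,\qquad g_2=h_2+\epsilon,\qquad g_3=h_3,\qquad g_4=h_4+\epsilon.$$
These four integers have the same $\psi$-colour, so (5) holds as before. With $E'=E-\epsilon$, we have
$$g_3=g_1-D,\qquad g_4=g_1-E',\qquad g_2=g_1-D-E'.$$
By (4) and (5), $v=Dw+E'w'$ for some $w,w'\in\mathcal W$. There are four possibilities.

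**(i) $w'=0$.** Then $(2DE,v)=D(2E,w)$.

**(ii) $w=0$ and $\epsilon=0$.** Then $(2DE,v)=E'(2D,w')$.

**(iii) $w=0$ and $\epsilon\ne0$.** Modulo 10, we have $h_1\equiv h_3\not\equiv h_2\equiv h_4$. Let $\lambda^*\in\mathbb Z^R$ agree with $\lambda$ on the states of residue $h_1$ and vanish on the others. By (B1) and (B4),
$$E'\langle\lambda^*,w'\rangle=\langle\lambda^*,v\rangle=\sum_{j\equiv h_1\ (\mathrm{mod}\ 10)}j\,(b_j(x)-b_j(x'))=D.$$
Hence $(2DE,v)=E'\,(2E\langle\lambda^*,w'\rangle,\,w')$, and $|2E\langle\lambda^*,w'\rangle|\le24Bn$.

**(iv) $w\ne0$ and $w'\ne0$.** Put $\alpha=\langle c,w\rangle$ and $\beta=\langle c,w'\rangle$. Both are nonzero, and (C2) gives
$$\alpha(g_1-g_3)+\beta(g_1-g_4)\equiv0\pmod P.$$
If $\alpha+\beta\ne0$, Lemma 8 gives $g_1\equiv g_3\equiv g_4\pmod P$. If $\alpha+\beta=0$, then $g_3\equiv g_4\pmod P$. Since $g_1+g_2=g_3+g_4$, this implies $(g_3-g_1)+(g_3-g_2)\equiv0$, and Lemma 8 gives the same conclusion. So $P$ divides both $D$ and $E'$, and $(2DE,v)$ itself belongs to $\mathcal V$.

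This proves the claim and Theorem 2(a). ∎

## 5. Four or more deletions

We use the following theorem of Yekhanin and Dumer [15, Section III], stated for minimum distance $t+1$.

> If $d>(t-2)!$ and $p>t-2$ are primes, there is a linear code over $\mathbb F_p$ of length $p^d$, Hamming distance at least $t+1$, and codimension at most $(t-2)d+\lceil d/(t-1)\rceil+1$.

We apply it to groups of blocks. Changes at the borders of groups are rarer, and we handle them greedily, as in Varshamov's bound [14].

**Proof of Theorem 2(c).** Let $t\ge4$, and choose a prime $d$ with $(t-2)!<d\le2(t-2)!$. Then $d\ge3$ and $td+1\le t!$. Put $T=\lceil n^{1/(td+1)}\rceil$. Split $[n]$ into $M=\lceil n/T\rceil\le T^{td}$ consecutive *groups* of size $T$, the last possibly shorter. Call $j$ a *border position* if $j\equiv0$ or $-1\pmod T$.

A *pattern* is a nonempty set $Z\subseteq[n]$ covered by $t$ triples, together with distinct states $s_j,s'_j$ for each $j\in Z$. There are at most $T^t(\log n)^{O(1)}$ patterns with $Z\subseteq[T]$. Choose a prime $p$ exceeding their number, with $T^t\le p\le T^t(\log n)^{O(1)}$.

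By a union bound, there is a function $a:\mathbb Z_T\times[R]\to\mathbb F_p$ such that
$$\sum_{j\in Z}\bigl(a(j,s_j)-a(j,s'_j)\bigr)\ne0$$
for every pattern lying inside a single group. Define $u(x)\in\mathbb F_p^M$ by summing $a(j,s_j(x))$ over each group.

Since $M\le p^d$ and $\lceil d/(t-1)\rceil+1\le d$, the quoted theorem gives a linear map $\Phi:\mathbb F_p^M\to\mathbb F_p^{(t-1)d}$ that is nonzero on every vector of Hamming weight between 1 and $t$. Its target has size at most $(n/T)^{t-1}(\log n)^{O(1)}$.

Call a pattern *special* if it contains two distinct border positions that are congruent modulo $T$. Fix a border position $j$, and count the special patterns whose largest border position is $j$. One covering triple contains $j$, and another contains a border position. So their number is at most
$$N_0=Mn^{t-2}(\log n)^{O(1)}.$$

Take the product of $\mathbb F_p^{(t-1)d}$ with a suitable cyclic group to obtain a group $G$ with
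$$N_0<|G|\le\frac{n^{t-1}}{T}(\log n)^{O(1)}.$$
For functions $f_j:[R]\to G$, define
$$\Psi(x)=\Phi(u(x))+\sum_{j\text{ border}}f_j(s_j(x)).$$
If $s(x)$ and $s(x')$ differ by a given pattern, then $\Psi(x)-\Psi(x')$ depends only on that pattern.

Choose the $f_j$ in increasing order of $j$. For a special pattern with largest border position $j$, the difference is $f_j(s_j)-f_j(s'_j)$ plus a quantity already fixed. A uniformly random $f_j$ makes it zero with probability $1/|G|$. Since $|G|>N_0$, we can choose the $f_j$ so that every special pattern gives a nonzero difference.

Use the location check, the check $\Psi$, and the two sums
$$\sum_{j\equiv0\ (\mathrm{mod}\ T)}s_j(x)\bmod R,\qquad\sum_{j\equiv-1\ (\mathrm{mod}\ T)}s_j(x)\bmod R.$$
Suppose distinct $x,x'$ contain a common $y$ and agree on these checks. By the location check, (B2) and (B3), their state vectors differ by a pattern, with underlying set $Z$.

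If $Z$ contains a border position, the last two checks force it to contain another in the same residue class modulo $T$. The pattern is then special, so $\Psi(x)\ne\Psi(x')$.

If $Z$ contains no border position, then its intersection with each triple lies in a single group. So $u(x)-u(x')$ has weight between 1 and $t$, and the terms $f_j$ cancel. Again $\Psi(x)\ne\Psi(x')$.

Both cases are contradictions. The total cost is $n^{2t-1}(\log n)^{O(1)}/T$, and $T\ge n^{1/t!}$. Proposition 3 completes the proof. ∎
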